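\documentclass[12pt,twoside]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}

\def\R{{\mathbb R}}
\def\E{{\mathcal E}}
\def\I{{\mathcal I}}
\newcommand{\CVD}{\hfill $\rule{2.6mm}{2.6mm}$\medskip}
\newcommand{\PF}{\noindent{\bf Proof. }}

\title[Stable boundary phase transitions]{Rigidity of stable boundary phase
transitions\\ in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study bounded stable solutions $u=u(y,x)$ of
$$
\left\{\begin{array}{ll}
{\rm div}\,(x^\alpha\nabla u)=0 & \mbox{on }\R^n\times(0,+\infty),\\
-x^\alpha u_x=f(u) & \mbox{on }\R^n\times\{0\}.
\end{array}\right.
$$
They are known to depend on only one of the $y$ variables when $n=2$. We prove
the same for $n=3$ and every $\alpha\in(0,1)$, provided that each stable
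constant state is a local minimum of the potential. For $\alpha<2/5$ the
nonlinearity $f\in C^1$ is arbitrary.

The proof rests on a family of geometric inequalities of Poincar\'e type. It
also gives the De Giorgi conjecture for $(-\Delta)^s w=w-w^3$ in $\R^4$ for
all $s\in(0,1/2)$, and the flatness of stable nonlocal minimal cones in $\R^3$
for all values of the fractional parameter.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper is about the symmetry of stable solutions of the boundary reaction
problem
\begin{equation}\label{eq}
\left\{\begin{array}{ll}
{\rm div}\,(x^\alpha\nabla u)=0 & \mbox{on }\R^{n+1}_+:=\R^n\times(0,+\infty),\\
-x^\alpha u_x=f(u) & \mbox{on }\R^n\times\{0\},
\end{array}\right.
\end{equation}
where points are written $X=(y,x)$. This is the model case $a=x^\alpha$, $g=0$
of the equations $-{\rm div}\,(a(x,|\nabla u|)\nabla u)+g(x,u)=0$ treated by
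Sire and Valdinoci in \cite{SVb}. Their main theorem says that, when $n=2$, a
bounded stable solution depends on one Euclidean variable on each slice
$\{x={\rm const}\}$. Our aim is to pass from $n=2$ to $n=3$ for \eqref{eq}.

The standing assumptions are the following.
\begin{itemize}
\item $n\ge2$ and $\alpha\in(0,1)$. We put $\sigma:=1-\alpha\in(0,1)$.
\item $f\in C^1(\R)$. We denote by $W$ a potential, so that $W'=-f$.
\item $u$ is bounded, $x^\alpha|\nabla u|^2$ is integrable on every half-ball
$B_R^+:=B_R\cap\R^{n+1}_+$, and
$\int_{\R^{n+1}_+}x^\alpha\nabla u\cdot\nabla\xi=\int_{\R^n}f(u)\xi$ for all
$\xi\in C_c^\infty(\R^{n+1})$.
\end{itemize}
By \cite{CS}, the trace $w:=u(\cdot,0)$ solves $(-\Delta)^{s}w=f(w)$, up to a
positive factor, with $s=\sigma/2\in(0,1/2)$. We call $u$ \emph{stable} if
\begin{equation}\label{sta}
\int_{\R^{n+1}_+}x^\alpha|\nabla\xi|^2\ \ge\ \int_{\R^n}f'(u)\,\xi^2
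\qquad\mbox{for all }\xi\in C_c^\infty(\R^{n+1}).
\end{equation}
We call $u$ \emph{one-dimensional} if $u(y,x)=u_o(\omega\cdot y,x)$ for some
function $u_o$ and some unit vector $\omega$ independent of $x$.

\medskip

We first state a geometric inequality, and then the symmetry results that
follow from it. In integrals over $y,z\in\R^n$ we write
$$K:=|y-z|^{-n-\sigma}.$$
For a function $w$ of locally bounded variation we write $Dw=\nu\mu$, where
$\mu=|Dw|$ and $|\nu|=1$. Thus $\nu$ is the normal to the level sets of $w$.
For $|e|\le1$ we set
$$G_e:=1-e\cdot\nu .$$

\begin{thm}\label{POIN}
Let $u$ be a bounded stable solution of \eqref{eq}, with trace $w$, and let
$\phi:\R^n\to\R$ be Lipschitz and compactly supported. Then, for $|e|\le1$,
\begin{equation}\label{P1}
\begin{split}
&\iint G_e(y)\,\big(1-\nu(y)\cdot\nu(z)\big)\,\phi(y)^2\,K\,d\mu(y)\,d\mu(z)\\
&\qquad\le\frac12\iint G_e(y)\,G_e(z)\,\big(\phi(y)-\phi(z)\big)^2\,K\,
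d\mu(y)\,d\mu(z).
\end{split}
\end{equation}
Moreover, the positive and negative parts of $v:=\partial_e w$ satisfy
\begin{equation}\label{P2}
\iint v_-(y)\,v_+(z)\,\phi(y)^2\,K\,dy\,dz\le
\frac12\iint v_-(y)\,v_-(z)\,\big(\phi(y)-\phi(z)\big)^2\,K\,dy\,dz .
\end{equation}
\end{thm}

For $e=0$, formula \eqref{P1} is the nonlocal form of the inequality of
Sternberg and Zumbrun \cite{SZ}, on which \cite{SVa,SVb} are based. The idea
of controlling the product $v_-(y)v_+(z)$ through stability comes from
\cite{CSV}. What matters for us is that the right-hand sides of \eqref{P1} and
\eqref{P2} vanish on monotone one-dimensional solutions when $e$ is well chosen.

To state the main result, let $J:=[\inf u,\sup u]$. We call $t\in J$ a
\emph{stable state} if $f(t)=0$ and $f'(t)\le0$, that is, if the constant $t$
is a stable solution. Consider the condition
\begin{equation}\label{W1}
\mbox{every stable state is a local minimum point of $W|_J$.}
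\end{equation}

\begin{thm}\label{SYM}
Let $n=3$ and $\alpha\in(0,1)$, and let $u$ be a bounded stable solution of
\eqref{eq}. If $\alpha\ge2/5$, assume also \eqref{W1}. Then $u$ is
one-dimensional.
\end{thm}

Condition \eqref{W1} holds whenever the zeros of $f$ are simple. So it covers
generic nonlinearities, with any number of wells of any depths, and in
particular the Allen--Cahn and Peierls--Nabarro models. Degenerate wells are
allowed as well.

For $n=2$ the conclusion is due to \cite{CSM} when $\alpha=0$, and to
\cite{SVa,SVb,CSi2} for the other exponents. For $n=3$ it was known for
monotone solutions \cite{CC,DFV}. For stable solutions with $n=3$ and a general
nonlinearity, the only earlier result we know is that of Figalli and Serra
\cite{FS}, for $\alpha=0$. For nondegenerate double-well potentials, Cabr\'e,
Cinti and Serra \cite{CCSb} reduced the problem to the classification of stable
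nonlocal minimal cones. This settled the case of $\alpha$ close to $0$
\cite{CCSa,CCSb}, now extended up to $n=7$ \cite{CDSV,DSTV}, and, by the work
of Tsiamis \cite{Ts}, the case of $\alpha$ close to $1$. Neither range is
explicit. Theorem \ref{SYM} fills the interval between them and does not need
the double-well structure. For the classical Allen--Cahn equation in $\R^3$,
see \cite{CFFFS,LLWWWW}.

For monotone solutions we gain one more dimension. Here we use the condition
\begin{equation}\label{W2}
\mbox{every stable state is a global minimum point of $W|_J$.}
\end{equation}

\begin{thm}\label{MON}
Let $n=4$ and $\alpha\in(0,1)$, and let $u$ be a bounded solution of \eqref{eq}
with $\partial_{y_4}w>0$. If $\alpha\ge1/5$, assume also \eqref{W2}. Then $u$
is one-dimensional.
\end{thm}

Since $f(t)=t-t^3$ satisfies \eqref{W2}, the fractional De Giorgi conjecture
holds in $\R^4$ for every $s\in(0,1/2)$, with no assumption on the limits at
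infinity. The papers \cite{CCSb,Ts} give this for $s$ near the two endpoints.

The same argument classifies the cones mentioned above. Let
$\Omega\subset\R^3$ be an open cone such that
$\Sigma:=\partial\Omega\setminus\{0\}$ is a nonempty smooth surface, with inner
normal $\nu$ and area measure $\mu$. One says that $\Omega$ is a stable
$\sigma$-minimal cone if its nonlocal mean curvature \cite{CRS}, relative to
$K$, vanishes on $\Sigma$ and
\begin{equation}\label{stacone}
\iint\big(1-\nu(y)\cdot\nu(z)\big)\,\xi(y)^2\,K\,d\mu\,d\mu\le
\frac12\iint\big(\xi(y)-\xi(z)\big)^2K\,d\mu\,d\mu
\end{equation}
for all $\xi\in C_c^\infty(\Sigma)$.

\begin{thm}\label{CONE}
For every $\sigma\in(0,1)$, every stable $\sigma$-minimal cone in $\R^3$ that
is smooth away from the origin is a half-space.
\end{thm}

This was proved in \cite{CCSa} for $\sigma$ close to $1$ and in \cite{Ts} for
$\sigma$ close to $0$.

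The statement one would like best is Theorem \ref{SYM} for all
$\alpha\in(-1,1)$ and all $f$. We do not reach it: the range $\alpha<0$ is not
treated, and we need \eqref{W1} when $\alpha\ge2/5$. Nor do we treat the
gradient-dependent coefficients and the bulk terms allowed in \cite{SVb}.

\medskip

Theorem \ref{POIN} is proved in Section \ref{S2}. In Section \ref{S3} we derive
energy bounds and obtain a homogeneous blow-down. Section \ref{S4}, the core of
the paper, shows that in $\R^3$ such a blow-down is flat. Section \ref{S5}
transfers this information back to $u$, and Section \ref{S6} contains some
comments.

\section{The geometric inequalities: proof of Theorem \ref{POIN}}\label{S2}

We recall some standard facts on bounded solutions of \eqref{eq}; see
\cite{CS,CSi1,Sil}. One has $u(\cdot,x)=P_x*w$, where
$$P_x(h):=c_{n,\sigma}\,x^\sigma(x^2+|h|^2)^{-(n+\sigma)/2}$$
has integral one. The trace satisfies
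\begin{equation}\label{tr}
\int_{\R^n}\big(w(y)-w(z)\big)K\,dz=c_*f(w(y)),\qquad c_*=c_*(n,\sigma)>0,
\end{equation}
and $\|w\|_{C^{1,\gamma}(\R^n)}<\infty$ for every $\gamma<\sigma$. The
functions $\nabla_yu$ and $x^\alpha u_x$ are bounded and continuous up to
$\{x=0\}$. Finally, set
$$\langle\xi,\eta\rangle:=\frac12\iint\big(\xi(y)-\xi(z)\big)\cdot
\big(\eta(y)-\eta(z)\big)\,K\,dy\,dz .$$
Then the least weighted Dirichlet energy of an extension of $\xi$ to
$\R^{n+1}_+$ is $\langle\xi,\xi\rangle/c_*$.

Let $V:=c_*f'(w)$ and fix $\gamma\in(\sigma/2,\sigma)$. Differentiating
\eqref{tr} in the sense of distributions, and using \eqref{sta}, we get
\begin{equation}\label{lin}
\langle\nabla w,\eta\rangle=\int V\,\nabla w\cdot\eta,\qquad\qquad
\int V\xi^2\le\langle\xi,\xi\rangle .
\end{equation}
By density, these hold for all compactly supported $\eta:\R^n\to\R^n$ and
$\xi:\R^n\to\R$ of class $C^\gamma$. The inequality in \eqref{lin} is
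equivalent to \eqref{sta}.

Let $G$ be either $G(p):=|p|-e\cdot p$ or $G(p):=(e\cdot p)_-$. In both cases
$Z:=\nabla(G^2/2)$ is Lipschitz and $Z(p)\cdot p=G(p)^2$. Put
$\xi:=G(\nabla w)$ and $\zeta:=Z(\nabla w)$. By \eqref{lin},
$$\langle\nabla w,\zeta\phi^2\rangle=\int V\xi^2\phi^2
\le\langle\xi\phi,\xi\phi\rangle .$$
Let $\Gamma(y,z):=\xi(y)\xi(z)-\zeta(y)\cdot\nabla w(z)$. Expanding the
products, we find
\begin{align*}
&\big(\nabla w(y)-\nabla w(z)\big)\cdot\big((\zeta\phi^2)(y)-(\zeta\phi^2)(z)\big)
-\big((\xi\phi)(y)-(\xi\phi)(z)\big)^2\\
&\qquad=\Gamma(y,z)\phi(y)^2+\Gamma(z,y)\phi(z)^2
-\xi(y)\xi(z)\big(\phi(y)-\phi(z)\big)^2 .
\end{align*}
For the first choice of $G$ we have
$\Gamma(y,z)=\xi(y)\,|\nabla w(z)|\,(1-\nu(y)\cdot\nu(z))$. For the second we
have $\Gamma(y,z)=v_-(y)v_+(z)$. In particular $\Gamma\ge0$. Integrating
against $K$ gives \eqref{P1} and \eqref{P2}.~\CVD

\section{Energy bounds and blow-downs}\label{S3}

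In this section $u$ is a bounded stable solution and $n\ge2$ is arbitrary. We
write
$$d:=n-\sigma,\qquad r:=|X|,\qquad \E(R):=\int_{B_R^+}x^\alpha|\nabla u|^2 .$$
The rescalings $u_R(X):=u(RX)$, with traces $w_R$, are stable solutions for the
nonlinearity $R^\sigma f$.

The bounds of the next lemma are essentially those of \cite{CSV,CCSb,GL}. We
include a short proof.

\begin{lemma}\label{BV}
There are $C,\kappa>0$, depending only on $n$, $\sigma$ and $\|u\|_\infty$,
such that for all $y\in\R^n$, $R>0$ and $\delta\in(0,1]$,
\begin{gather}
\mu(B_R(y))\le CR^{n-1},\label{dens}\\
\int_{B_1\times(0,\delta)}x^\alpha|\nabla u_R|^2\le C\delta^\kappa,
\qquad\qquad \E(R)\le CR^d.\label{en}
\end{gather}
\end{lemma}

\PF The constants do not depend on $f$, so we may take $R=1$. Let
$M:=\sup_y\mu(B_1(y))$, which is finite. Take $\phi\in C_c^\infty(B_2)$ with
$\phi\ge0$ and $\phi=1$ on $B_1$. Symmetrizing \eqref{P1} with $e=0$, we get
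\begin{align*}
&\iint\big(|\nabla w(y)||\nabla w(z)|-\nabla w(y)\cdot\nabla w(z)\big)
\phi(y)\phi(z)\,K\\
&\qquad\le\frac12\iint\nabla w(y)\cdot\nabla w(z)\,
\big(\phi(y)-\phi(z)\big)^2K .
\end{align*}
Since $\sigma<1$, the $z$-gradient of $(\phi(y)-\phi(z))^2K$ has $L^1$ norm at
most $C(1+|y|)^{-n-\sigma}$. An integration by parts in $z$ therefore bounds the
right-hand side by $CM$. The left-hand side is at least
$$4^{-n-\sigma}\Big[\Big(\int\phi|\nabla w|\Big)^2
-\Big|\int w\nabla\phi\Big|^2\Big].$$
The same holds for the translates of $w$. Hence $M^2\le C(M+1)$, which gives
\eqref{dens}.

Now fix $\gamma$ with $\sigma/2<\gamma<\min\{\sigma,1/2\}$. By \eqref{dens},
$$\|w(\cdot-h)-w\|^2_{L^2(B_1)}\le C\min\{|h|,1\}\le C|h|^{2\gamma}.$$
The full gradient of $P_x(h)$ in $(h,x)$ has zero integral in $h$ and is bounded
by $CP_x(h)/x$. So Minkowski's inequality gives
$$\|\nabla u(\cdot,x)\|_{L^2(B_1)}\le\frac Cx\int|h|^\gamma P_x(h)\,dh
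\le Cx^{\gamma-1}.$$
This proves \eqref{en} with $\kappa:=2\gamma-\sigma$.~\CVD

By a dyadic decomposition, any measure satisfying \eqref{dens} also satisfies
\begin{equation}\label{pot}
\int\min\{|y-z|^2,T^2\}\,K\,d\mu(z)\le CT^{1-\sigma}
\qquad\mbox{for all $y\in\R^n$ and $T>0$.}
\end{equation}

The two properties that produce a nontrivial homogeneous blow-down are
\begin{equation}\label{hom}
\int_{\R^{n+1}_+\setminus B_2^+}x^\alpha u_r^2\,r^{-d}<\infty
\qquad\mbox{and}\qquad\liminf_{R\to\infty}R^{-d}\E(R)>0 .
\end{equation}
We obtain them in two ways. The first uses the radial test function of
\cite{CFRS}, which was applied to the half-Laplacian in \cite{CSP}. The second
uses the monotonicity formula of \cite{CC}, but the potential is now allowed to
change sign.

\begin{lemma}\label{RAD}
Suppose that $u$ is not constant.
\begin{itemize}
\item[(i)] If $\sigma>n/5$, then \eqref{hom} holds.
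\item[(ii)] Under \eqref{W1}, either \eqref{hom} holds or $\E(R)\le CR^{n-1}$
for all $R\ge1$.
\item[(iii)] Under \eqref{W2}, \eqref{hom} holds.
\end{itemize}
\end{lemma}

\PF Let $U:=X\cdot\nabla u=ru_r$, and let $\psi=\psi(r)$ be Lipschitz with
compact support. Multiply the equation by $U\psi$ and integrate over
$\{x>\varepsilon\}$. Since $xu_x$ and $x^{1+\alpha}|\nabla u|^2$ tend to zero
uniformly as $x\to0$, letting $\varepsilon\to0$ gives the Pohozaev identity
\begin{equation}\label{poh}
\int_{\R^n}f(w)\,(y\cdot\nabla w)\,\psi=\int_{\R^{n+1}_+}x^\alpha
\Big[r\psi'u_r^2-\frac12\,(d\,\psi+r\psi')\,|\nabla u|^2\Big].
\end{equation}
Fix a smooth nonincreasing $\chi$ with $\chi=1$ on $[0,1]$ and $\chi=0$ on
$[2,\infty)$.

\smallskip
\emph{Proof of (i).} The quotients $(u_R-u)/(R-1)$ are locally bounded as
$R\to1$, and so are their Neumann data. By Caccioppoli's inequality they have
locally bounded energy. Hence $U$ has locally finite energy and solves weakly
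$${\rm div}\,(x^\alpha\nabla U)=0,\qquad -x^\alpha U_x=f'(w)U+\sigma f(w).$$
Let $\phi=\phi(r)$ be Lipschitz with compact support. Testing this problem with
$U\phi^2$, and \eqref{sta} with $U\phi$, we get
$$0\le\int_{\R^{n+1}_+}x^\alpha U^2|\nabla\phi|^2
+\sigma\int_{\R^n}f(w)\,U\phi^2 .$$
Choose $\phi:=\min\{1,r^{-d/2}\}\,\chi(r/R)$ with $R\ge1$, and apply
\eqref{poh} with $\psi:=\phi^2$. The result is
$$\frac{\sigma d}2\,\E(1)+d\Big(\sigma-\frac d4\Big)
\int_{B_R^+\setminus B_1^+}x^\alpha u_r^2\,r^{-d}\le CR^{-d}\E(2R).$$
Now $\sigma>d/4$ is the same as $\sigma>n/5$. Also $\E(1)>0$, because $u$ is
analytic in $\R^{n+1}_+$ and not constant. Together with \eqref{en}, this gives
\eqref{hom}.

\smallskip
\emph{Proof of (ii).} Define
\begin{gather*}
E(R):=R^{-d}\int_{\R^{n+1}_+}x^\alpha|\nabla u|^2\chi(r/R),\qquad
\Pi(R):=R^{-d}\int_{\R^n}W(w)\,\chi(r/R),\\
H(R):=-R^{-d}\int_{\R^{n+1}_+}x^\alpha u_r^2\,\frac rR\,\chi'(r/R)\ \ge\ 0 .
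\end{gather*}
Since $f(w)\nabla w=-\nabla(W(w))$, identity \eqref{poh} with
$\psi:=\chi(r/R)$ reads
\begin{equation}\label{mono}
R\,\Big(\frac E2+\Pi\Big)'=H+\sigma\Pi .
\end{equation}
By \eqref{en}, the functions $E$, $RE'$ and $H$ are bounded. Hence
$|(R^{-\sigma}\Pi)'|\le CR^{-1-\sigma}$, and $R^{-\sigma}\Pi$ has a limit at
infinity. The same is true, with the same $C$, if the origin is moved to any
$y_o\in\R^n$. The limit does not depend on $y_o$, since $W(w)$ is bounded. We
add a constant to $W$ so that this limit is zero. Then
\begin{equation}\label{avg}
\Big|R^{-n}\int_{\R^n}W(w(y))\,\chi(|y-y_o|/R)\,dy\Big|\le CR^{-\sigma}
\qquad\mbox{for all $y_o$ and $R$.}
\end{equation}
In particular $\Pi$ and $R\Pi'$ are bounded.

Consider any points $y_k$ with $\mu(B_k(y_k))\le1/k$. Since $w$ is Lipschitz, a
subsequence of $w(y_k+\cdot)$ converges locally uniformly to a constant
$t\in J$. Passing to the limit in \eqref{tr} gives $f(t)=0$. Passing to the
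limit in the inequality in \eqref{lin}, and then dilating $\xi$, gives
$f'(t)\le0$. Finally \eqref{avg} gives $W(t)=0$. So
\begin{equation}\label{lim}
\mbox{$t$ is a stable state and $W(t)=0$.}
\end{equation}
By \eqref{W1}, $W(w(y_k))\ge0$ for large $k$ in this subsequence. Arguing by
contradiction, we deduce that there is $\ell>0$ such that $W(w(y))<0$ implies
$\mu(B_\ell(y))>1/\ell$. By Fubini's theorem and \eqref{dens}, the set
$\{W(w)<0\}\cap B_{R}$ then has measure at most $CR^{n-1}$ for $R\ge1$.
Therefore
\begin{equation}\label{neg}
\Pi(R)\ge-CR^{\sigma-1}\qquad\mbox{for }R\ge1 .
\end{equation}

Since $E/2+\Pi$ is bounded, \eqref{mono} and \eqref{neg} give
$$\int_1^\infty\big(H+|\Pi|\big)\frac{dR}R<\infty,$$
and $E/2+\Pi$ has a limit $\Theta$. The bound on $H$ is the first half of
\eqref{hom}, by Fubini's theorem. The bound on $\Pi$, together with the
boundedness of $R\Pi'$, shows that $\Pi\to0$. Thus $E\to2\Theta$. If
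$\Theta>0$, we have \eqref{hom}. If $\Theta=0$, then by \eqref{mono} and
\eqref{neg},
$$\frac{E(R)}2=-\Pi(R)-\int_R^\infty\big(H(t)+\sigma\Pi(t)\big)\frac{dt}t
\le CR^{\sigma-1},$$
and so $\E(R)\le CR^{n-1}$.

\smallskip
\emph{Proof of (iii).} Points $y_k$ as above exist, by \eqref{dens} and an
averaging argument. So \eqref{lim} and \eqref{W2} show that $W\ge0$ on $J$. By
\eqref{mono}, $E/2+\Pi$ is then positive and nondecreasing. Hence
$\Theta>0$.~\CVD

\begin{lemma}\label{BLOW}
Assume \eqref{hom}. Then there are $R_k\to\infty$ such that $w_k:=w_{R_k}$
converges in $L^1_{\rm loc}$ to a nonconstant function
$w_\infty\in BV_{\rm loc}(\R^n)$, homogeneous of degree zero. Writing
$Dw_k=\nu_k\mu_k$ and $Dw_\infty=\nu_\infty\mu_\infty$, we have
\begin{equation}\label{resh}
\int\Phi(y,\nu_k)\,d\mu_k\to\int\Phi(y,\nu_\infty)\,d\mu_\infty
\qquad\mbox{for all }\Phi\in C_c(\R^n\times S^{n-1}).
\end{equation}
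Moreover $(\nu_\infty,\mu_\infty)$ satisfies \eqref{dens} and \eqref{P1}.
\end{lemma}

\PF The limit exists and satisfies \eqref{dens}, by compactness in $BV$. The
functions $u_{R_k}$ converge to $u_\infty:=P_x*w_\infty$ in
$C^1_{\rm loc}(\R^{n+1}_+)$. By \eqref{en}, their energies in $B_1^+$ converge
too. So \eqref{hom} shows that $u_\infty$ is nonconstant and has zero radial
derivative. Hence $w_\infty$ is nonconstant and homogeneous.

We may assume that $\mu_k$ converges weakly to a measure
$\bar\mu\ge\mu_\infty$. Divide a cube $Q$ into $N^n$ equal cubes $Q_i$. By
\eqref{P1} with $e=0$ and $\phi=1$ on $Q$, and by \eqref{pot},
$$\sum_i\Big(\mu_k(Q_i)^2-|Dw_k(Q_i)|^2\Big)\le C_QN^{-n-\sigma}.$$
Since $(a-b)^2\le a^2-b^2$ for $a\ge b\ge0$, the Cauchy--Schwarz inequality
gives
$$\mu_k(Q)\le\sum_i|Dw_k(Q_i)|+C_QN^{-\sigma/2}.$$
For almost every translate of $Q$, all the boundaries $\partial Q_i$ are
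$\bar\mu$-negligible, for every $N$. Letting $k\to\infty$ and then
$N\to\infty$, we get $\bar\mu(Q)\le\mu_\infty(Q)$. Thus $\bar\mu=\mu_\infty$,
and \eqref{resh} follows from Reshetnyak's continuity theorem
\cite[Theorem 2.39]{AFP}.

By \eqref{resh}, the left-hand side of \eqref{P1}, whose integrand is
nonnegative, is lower semicontinuous along the sequence. On the right-hand
side, the regions $|y-z|\le t$ and $|y-z|\ge T$ contribute $O(t^{1-\sigma})$ and
$O(T^{-1-\sigma})$ uniformly in $k$, by \eqref{pot}. So the right-hand side
converges, and \eqref{P1} passes to the limit.~\CVD

\section{Flatness of cones: proof of Theorem \ref{CONE}}\label{S4}

For a general $f$ the blow-down may take many values, and we know nothing about
its regularity. We therefore prove a statement about arbitrary homogeneous $BV$
functions.

\begin{thm}\label{FLAT}
Let $w\in BV_{\rm loc}(\R^3)$ be nonconstant and homogeneous of degree zero,
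with $Dw=\nu\mu$. Suppose that \eqref{P1} holds, with finite right-hand side,
for all $|e|\le1$ and all Lipschitz $\phi$ compactly supported in
$\R^3\setminus\{0\}$. Then $\nu$ is constant $\mu$-almost everywhere.
\end{thm}

Let $\bar w\in BV(S^2)$ be the restriction of $w$ to the unit sphere, and let
$m:=|D\bar w|$. Then $D\bar w=\nu m$, the vector $\nu(q)$ is orthogonal to $q$,
and $d\mu=r\,dr\,dm$. For $p,q\in S^2$ we set
$$\lambda:=\frac{|p-q|}2\in[0,1],\qquad L:=m(S^2)>0,\qquad
\beta:=\frac{1-\sigma}2\in\Big(0,\frac12\Big).$$
With $\tau$ and $\rho$ related by $\rho=\sinh(\tau/2)$, define
$$k_0(\lambda):=\int_0^\infty\frac{\cosh\beta\tau}{\cosh(\tau/2)}\,
\frac{d\rho}{(\rho^2+\lambda^2)^{2-\beta}},\qquad
k_1(\lambda):=\int_0^\infty\frac{\cosh\beta\tau-1}{\cosh(\tau/2)}\,
\frac{d\rho}{(\rho^2+\lambda^2)^{2-\beta}} .$$

We first reduce \eqref{P1} to the sphere by means of the critical Hardy profile.
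This device is used in \cite{DPW,CCSa}, and the same two kernels appear in
\cite{Ts}.

\begin{lemma}\label{SPH}
For $|e|\le1$,
\begin{equation}\label{sph}
\iint G_e(p)\big(1-\nu(p)\cdot\nu(q)\big)\,k_0(\lambda)\,dm\,dm
\le\iint G_e(p)G_e(q)\,k_1(\lambda)\,dm\,dm<\infty .
\end{equation}
\end{lemma}

\PF Write $y=\exp(a)\,p$ and $z=\exp(a+\tau)\,q$. Then
$$K\,d\mu\,d\mu=\exp\big(\beta(2a+\tau)\big)\,
(2\cosh\tau-2p\cdot q)^{\beta-2}\,da\,d\tau\,dm\,dm,$$
and $2\cosh\tau-2p\cdot q=4(\rho^2+\lambda^2)$. Take
$\phi(y):=|y|^{-\beta}\chi(\log|y|)$, where $\chi\in C^\infty_c(\R)$ and
$\int\chi^2=1$. We integrate in $a$ and symmetrize in $\tau$. The factor
$\phi(y)^2$ then produces $\cosh\beta\tau$. The factor
$\frac12(\phi(y)-\phi(z))^2$ produces
$$\cosh\beta\tau-1+\frac12\int\big(\chi(a+\tau)-\chi(a)\big)^2da .$$
The last term is nonnegative and at most
$\frac12\tau^2\|\chi'\|_2^2\le\beta^{-2}\|\chi'\|_2^2\,(\cosh\beta\tau-1)$. We
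change variable from $\tau$ to $\rho$ and let $\|\chi'\|_2\to0$.~\CVD

Next we bound the kernels, uniformly in $\beta$.

\begin{lemma}\label{KER}
There is a positive measure $\vartheta$ on $(0,1/2)$, of mass at most $4/15$,
such that for $\lambda\in(0,1]$
$$\frac{k_0(\lambda)}{k_0(1)}\ge\frac1{\lambda^2},\qquad
\frac{k_1(\lambda)}{k_0(1)}\le\frac8{15}+F(\lambda),\qquad\mbox{where}\quad
F(\lambda):=\int\frac{\rho^2\,d\vartheta(\rho)}{(\rho^2+\lambda^2)^{3/2}} .$$
\end{lemma}

\PF The ratio $\cosh\beta\tau/\cosh(\tau/2)$ decreases in $\rho$. So the
substitution $\rho\mapsto\lambda\rho$ gives
$k_0(\lambda)\ge\lambda^{2\beta-3}k_0(1)\ge\lambda^{-2}k_0(1)$. The
substitution $t=\exp\tau$ gives
$$k_0(1)=4^{1-\beta}\int_0^\infty\frac{t\,dt}{(1+t)^{4-2\beta}}
=\frac{4^{1-\beta}}{(2-2\beta)(3-2\beta)} .$$
Let $d\vartheta:=2\beta^2\rho^{2\beta-1}d\rho/k_0(1)$ on $(0,1/2)$. Its mass is
$$M:=\frac{\beta\,4^{-\beta}}{k_0(1)}=\frac{\beta(1-\beta)(3-2\beta)}2
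\le\frac4{15},$$
because the numbers $5\beta$, $3-3\beta$, $3-2\beta$ have sum $6$, and hence
product at most $8$.

Comparing power series, we have $\cosh\beta\tau-1\le4\beta^2(\cosh(\tau/2)-1)$.
Also $(\rho^2+\lambda^2)^{\beta-1/2}\le\rho^{2\beta-1}$. Therefore
$$k_1(\lambda)\le4\beta^2\int_0^\infty\Big(1-\frac1{\sqrt{1+\rho^2}}\Big)
\frac{\rho^{2\beta-1}\,d\rho}{(\rho^2+\lambda^2)^{3/2}} .$$
The bracket is at most $\rho^2/2$, so the interval $(0,1/2)$ contributes at most
$k_0(1)F(\lambda)$. For the rest we use
$$\int_{1/2}^\infty\Big(1-\frac1{\sqrt{1+\rho^2}}\Big)\frac{d\rho}{\rho^3}
=2-\sqrt5+\frac12\log(2+\sqrt5)=0.485\ldots<\frac12 .$$
Thus $(1/2,\infty)$ contributes at most
$4\beta^2\cdot2^{1-2\beta}\cdot\frac12=4\beta Mk_0(1)\le\frac8{15}k_0(1)$.~\CVD

The kernel $F$ is singular, so we must prevent $m$ from concentrating. The next
lemma does this by a calibration. It holds for every $\bar w\in BV(S^2)$ and
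uses no equation.

\begin{lemma}\label{CAL}
Let $p\in S^2$, let $\nu_o$ be a unit vector orthogonal to $p$, and let
$0<\rho\le1/2$. Then
$$\int\frac{\rho^2\,dm(q)}{(\rho^2+\lambda^2)^{3/2}}\le\frac45\,L
+\frac12\int\frac{1-\nu_o\cdot\nu(q)}{\lambda^2}\,dm(q).$$
\end{lemma}

\PF Put $c:=p\cdot q=1-2\lambda^2$ and $S:=(\rho^2+\lambda^2)^{1/2}$. Define
$$b(c):=\frac1S-\frac12,\qquad A:=c\,b-(1-c^2)\,b'(c),\qquad
\Psi(q):=b(p\cdot q)\,(p\times\nu_o)\cdot q .$$
Then $b\ge0$ and $b'=1/(4S^3)\ge0$. The tangent field $\nabla\Psi\times q$ is
smooth and divergence free on $S^2$. Hence
\begin{equation}\label{null}
\int\nabla\Psi\cdot(q\times\nu)\,dm=0 .
\end{equation}

Choose a positive orthonormal basis with $p=e_1$ and
$q=\cos t\,e_1+\sin t\,e_2$, so that $c=\cos t$. Let
$q^\perp:=-\sin t\,e_1+\cos t\,e_2$, and write
$$\nu_o=\xi_oe_3+\eta_oe_2,\qquad \nu(q)=\xi e_3+\eta q^\perp .$$
Then $p\times\nu_o=\eta_oe_3-\xi_oe_2$ and
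$q\times\nu=\eta e_3-\xi q^\perp$. It follows that
$$\nabla\Psi\cdot(q\times\nu)=A\,\xi_o\xi+b\,\eta_o\eta,\qquad
\nu_o\cdot\nu=\xi_o\xi+c\,\eta_o\eta .$$
We have $A\le cb$ and $(1-c)(1-\xi_o\xi+\eta_o\eta)\ge0$. Therefore
\begin{align*}
A-\nabla\Psi\cdot(q\times\nu)&\le b\,\big[c(1-\xi_o\xi)-\eta_o\eta\big]\\
&\le b\,\big[1-\xi_o\xi-c\,\eta_o\eta\big]=b\,(1-\nu_o\cdot\nu).
\end{align*}
Moreover $b\le1/\lambda-1/2\le1/(2\lambda^2)$. So \eqref{null} gives
\begin{equation}\label{Abound}
\int A\,dm\le\frac12\int\frac{1-\nu_o\cdot\nu}{\lambda^2}\,dm .
\end{equation}

Finally, using $1-c^2=4\lambda^2(1-\lambda^2)$ and setting
$\theta:=\lambda/S\in[0,1]$, we compute
$$\frac{\rho^2}{S^3}-A=\frac{\lambda^2(2\rho^2+\lambda^2)}{S^3}+\frac12-\lambda^2
=\frac12+\theta(2-\theta^2)\,\lambda-\lambda^2 .$$
Since $\theta^2(2-\theta^2)^2\le32/27$, this is at most
$\frac12+\frac8{27}<\frac45$. Integrating and using \eqref{Abound}, we obtain
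the claim.~\CVD

\noindent{\bf Proof of Theorem \ref{FLAT}.} Define
$$\bar\nu:=\int\nu\,dm,\qquad
\I(p):=\int\frac{1-\nu(p)\cdot\nu(q)}{\lambda^2}\,dm(q).$$
Since $\lambda\le1$,
\begin{equation}\label{Ilow}
\I(p)\ge L-\nu(p)\cdot\bar\nu .
\end{equation}
Lemma \ref{CAL} with $\nu_o:=\nu(p)$ gives
$\int F(\lambda)\,dm(q)\le\frac{16}{75}L+\frac2{15}\I(p)$. We insert Lemma
\ref{KER} into \eqref{sph}, and use $2G_e(p)G_e(q)\le G_e(p)^2+G_e(q)^2$ in the
term containing $F$. This yields
\begin{equation}\label{key}
\int G_e\,\I\,dm\le\frac8{15}\Big(\int G_e\,dm\Big)^2
+\int G_e^2\,\Big(\frac{16}{75}L+\frac2{15}\I\Big)\,dm .
\end{equation}
All the terms are finite, because $\int\I\,dm<\infty$ by \eqref{sph} with $e=0$.

Take first $e=0$, so that $G_e=1$. By \eqref{Ilow} and \eqref{key},
$$L^2-|\bar\nu|^2\le\int\I\,dm\le\frac{15}{13}\cdot\frac{56}{75}\,L^2
=\frac{56}{65}\,L^2 .$$
Hence $|\bar\nu|^2\ge\frac9{65}L^2$, and in particular
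\begin{equation}\label{third}
|\bar\nu|>L/3 .
\end{equation}

Now take $e:=\bar\nu/|\bar\nu|$. Then $\int G_e\,dm=L-|\bar\nu|$, and
\eqref{Ilow} becomes $\I\ge\int G_e\,dm+|\bar\nu|\,G_e$. Since $G_e^2\le2G_e$,
we deduce from \eqref{key} that
\begin{align*}
\frac{11}{15}\Big[\Big(\int G_e\,dm\Big)^2+|\bar\nu|\int G_e^2\,dm\Big]
&\le\frac{11}{15}\int G_e\,\I\,dm\\
&\le\frac8{15}\Big(\int G_e\,dm\Big)^2+\frac{16}{75}\,L\int G_e^2\,dm .
\end{align*}
If $\int G_e^2\,dm>0$, this forces $|\bar\nu|\le\frac{16}{55}L<L/3$, against
\eqref{third}. So $G_e=0$, that is $\nu=e$, almost everywhere.~\CVD

The last step is in the spirit of the pinching theorem of \cite{Ts}, by which a
stable cone with almost constant normal is flat. Here the weak information
\eqref{third} is already enough, and it is available for every $\sigma$.

\medskip
\noindent{\bf Proof of Theorem \ref{CONE}.} Let
$V(y):=\int(1-\nu(y)\cdot\nu(z))K\,d\mu(z)$. By the translation invariance of
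the nonlocal mean curvature, the normal solves the Jacobi equation
$${\rm p.v.}\int_\Sigma\big(\nu(y)-\nu(z)\big)K\,d\mu(z)=V(y)\,\nu(y);$$
see \cite{DPW} or \cite[Section 2]{Ts}. This equation and \eqref{stacone} are
the two relations in \eqref{lin}, with $\nu$ in place of $\nabla w$ and $\mu$ in
place of Lebesgue measure. So the computation of Section \ref{S2} gives
\eqref{P1} for $\phi$ supported away from the origin, and the right-hand side is
finite because $\Sigma$ is a smooth cone. Theorem \ref{FLAT}, applied to the
characteristic function of $\Omega$, shows that $\nu$ is constant. Hence
$\Omega$ is a half-space.~\CVD

\section{One-dimensional symmetry: proofs of Theorems \ref{SYM} and
\ref{MON}}\label{S5}

For double-well potentials, the passage from a flat blow-down to symmetry is
made in \cite{CCSb} through density estimates and the improvement of flatness of
\cite{DSV}. We need an argument that does not see $f$, and we obtain one by a
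De Giorgi iteration on \eqref{P2}. An iteration of this type on the tilt of a
classical stable minimal hypersurface is used in \cite{Bel}.

\begin{lemma}\label{DG}
Let $u$ be a bounded stable solution, let $|e|=1$ and $v:=\partial_ew$. For
every $c_0>0$ there is $\varepsilon>0$, depending only on $n$, $\sigma$,
$\|u\|_\infty$ and $c_0$, such that if
$$\int_{B_1}v_+\ge c_0\qquad\mbox{and}\qquad
\int_{\R^n}\frac{v_-(y)\,dy}{(1+|y|)^{n+\sigma}}\le\varepsilon,$$
then $v\ge0$ in $B_{1/2}$.
\end{lemma}

\PF For $j\ge0$, let $r_j:=\frac12+2^{-j-1}$ and $a_j:=\int_{B_{r_j}}v_-$. In
\eqref{P2}, take $\phi$ equal to $1$ on $B_{r_{j+2}}$ and to $0$ outside
$B_{r_{j+1}}$, with $|\nabla\phi|\le C2^j$. The left-hand side is at least
$c_1\int v_-\phi^2$, where $c_1:=2^{-n-\sigma}c_0$.

Let $\theta:=(1-\sigma)/(n-1)$. By \eqref{pot},
$$\int_{B_{r_j}}v_-(z)\,|y-z|^2K\,dz
\le\inf_{t>0}\big(Ct^{1-\sigma}+t^{2-n-\sigma}a_j\big)\le Ca_j^\theta .$$
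So the pairs in $B_{r_j}\times B_{r_j}$ contribute at most $C4^ja_j^{1+\theta}$
to the right-hand side of \eqref{P2}. The other pairs contribute at most
$T_j\int v_-\phi^2$, where
$$T_j:=\sup_{y\in B_{r_{j+1}}}\int_{\R^n\setminus B_{r_j}}v_-(z)\,K\,dz
\le C\varepsilon+C\sum_{i<j}2^{i(n+\sigma)}a_i .$$
Here we used that $|y-z|\ge2^{-i-3}$ when $z\in B_{r_i}\setminus B_{r_{i+1}}$
and $i<j$. Consequently,
\begin{equation}\label{rec}
T_j\le c_1/2\qquad\Longrightarrow\qquad a_{j+2}\le C_14^ja_j^{1+\theta}.
\end{equation}

Fix $\Lambda\ge2^{n+2}$ with $\Lambda^\theta\ge4$. We claim that
$a_i\le\delta\Lambda^{-i}$ for all $i$, if first $\delta$ and then $\varepsilon$
are chosen small. For $i=0,1$ this follows from $a_i\le C\varepsilon$. Suppose
it holds for $i\le j+1$. Then $T_j\le C(\varepsilon+\delta)\le c_1/2$, and
\eqref{rec} gives
$$a_{j+2}\le C_1\delta^{1+\theta}\Lambda^{-j}\le\delta\Lambda^{-j-2},$$
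provided that $C_1\delta^\theta\le\Lambda^{-2}$. This proves the claim, and so
$\int_{B_{1/2}}v_-=0$.~\CVD

Both symmetry theorems will follow from the next criterion, which is valid in
every dimension and for every $f$.

\begin{thm}\label{AUX}
Let $u$ be a bounded stable solution satisfying \eqref{hom}, and let $w_\infty$
be as in Lemma \ref{BLOW}. Suppose that for some $e_o$ the measure
$\partial_{e_o}w_\infty$ is nonnegative and not zero. Then $u$ is
one-dimensional.
\end{thm}

\PF Consider the closed cone
${\mathcal A}:=\{e\in\R^n:\ \partial_ew\ge0\mbox{ in }\R^n\}$. Let $e$ be a unit
vector such that $\partial_ew_\infty$ is nonnegative and not zero. We claim that
$e$ is an interior point of ${\mathcal A}$.

By \eqref{resh} and \eqref{dens},
$\int(\partial_ew_k)_-(1+|y|)^{-n-\sigma}\to0$. By homogeneity,
$\partial_ew_\infty(B_1)>0$, so $\liminf\int_{B_1}(\partial_ew_k)_+>0$. If $e$
is replaced by a unit vector $e'$, both integrals change by at most $C|e-e'|$,
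uniformly in $k$. Thus Lemma \ref{DG} applies to $\partial_{e'}w_k$ for all
$e'$ close to $e$ and all large $k$. It gives $\partial_{e'}w\ge0$ in
$B_{R_k/2}$, and the claim follows by letting $k\to\infty$.

The subspace $\{e:\partial_ew_\infty=0\}$ does not contain $e_o$. So it lies in
a hyperplane $\omega^\perp$ with $|\omega|=1$ and $\omega\cdot e_o>0$. If
$e\in{\mathcal A}$ and $\omega\cdot e>0$, then $\partial_ew_\infty$ is
nonnegative and not zero. By the claim, the intersection of ${\mathcal A}$ with
the half-space $\{\omega\cdot e>0\}$ is open and contains $e_o$. It is also
relatively closed, so it is the whole half-space. Hence
$\omega^\perp\subset{\mathcal A}$, which means that $\partial_ew=0$ for
$e\perp\omega$. The same then holds for $u=P_x*w$.~\CVD

\noindent{\bf Proof of Theorem \ref{SYM}.} We may assume that $u$ is not
constant. Note that $\alpha<2/5$ means $\sigma>3/5$. By Lemma \ref{RAD}, either
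\eqref{hom} holds or $\E(R)\le CR^2$ for $R\ge1$.

In the first case, Lemma \ref{BLOW} and \eqref{pot} allow us to apply Theorem
\ref{FLAT}. Thus $Dw_\infty=e_o\mu_\infty$ for a unit vector $e_o$, with
$\mu_\infty\ne0$, and Theorem \ref{AUX} concludes the proof.

The second case is the one treated in \cite{SVa} and \cite[Theorem 4.2]{SVb},
and we recall the argument. Testing \eqref{sta} with $|\nabla_yu|\phi$, and the
equation for $u_{y_j}$ with $u_{y_j}\phi^2$, one gets
$$\int_{\{\nabla_yu\ne0\}}x^\alpha|\nabla_yu|^2\,
\Big|\nabla\frac{\nabla_yu}{|\nabla_yu|}\Big|^2\phi^2
\le\int_{\R^{n+1}_+}x^\alpha|\nabla_yu|^2|\nabla\phi|^2 .$$
Let $\phi$ be the logarithmic cutoff between $B_{\sqrt R}$ and $B_R$. The
quadratic energy growth makes the right-hand side $O(1/\log R)$. So the
direction of $\nabla_yu$ is constant on some open set. Since $u$ is analytic in
$\R^{n+1}_+$, it is one-dimensional.~\CVD

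\noindent{\bf Proof of Theorem \ref{MON}.} Let $v:=\partial_{y_4}w>0$. The
equation in \eqref{lin} does not use stability, and it gives
$\int V\xi^2=\langle v,\xi^2/v\rangle\le\langle\xi,\xi\rangle$. So $u$ is
stable. By parts (i) and (iii) of Lemma \ref{RAD}, \eqref{hom} holds. The
blow-down satisfies $\partial_{y_4}w_\infty\ge0$. If this measure is not zero,
Theorem \ref{AUX} applies.

Otherwise $w_\infty(y)=\tilde w(y')$, where $y=(y',y_4)$ and $\tilde w$ is
nonconstant and homogeneous in $\R^3$. We check that $\tilde w$ satisfies
\eqref{P1} in $\R^3$. Use \eqref{P1} for $w_\infty$ with the test function
$\phi(y')\chi(y_4/T)$, where $\chi\in C_c^\infty(\R)$ and $\int\chi^2=1$. Since
$\int K\,dz_4=c\,|y'-z'|^{-3-\sigma}$, the left-hand side equals $cT$ times the
three-dimensional one. On the right-hand side, split the increment of the test
function as
$$\big(\phi(y')-\phi(z')\big)\,\chi(z_4/T)
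+\phi(y')\,\big(\chi(y_4/T)-\chi(z_4/T)\big).$$
The square of the first term gives $cT$ times the three-dimensional right-hand
side, which is finite since $\tilde w$ inherits \eqref{dens}. For the second
term we use
$$\int\big(\chi(t/T)-\chi((t+h)/T)\big)^2dt\le\frac CT\min\{h^2,T^2\}.$$
By \eqref{pot}, its square contributes $O(T^{-\sigma})$. The mixed term is then
$o(T)$ by the Cauchy--Schwarz inequality. We divide by $T$ and let $T\to\infty$.

By Theorem \ref{FLAT}, $Dw_\infty$ has a constant direction, and Theorem
\ref{AUX} applies again.~\CVD

\section{Further comments on Theorem \ref{CONE} and on assumption
\eqref{W1}}\label{S6}

A cone in $\R^3$ that minimizes the $\sigma$-perimeter is stable, and it is
smooth away from its vertex by \cite{CRS,SaV,BFV}. Theorem \ref{CONE} shows
that, if nontrivial, it is a half-space. By the regularity theory of
\cite{CRS,BFV}, minimizers of the $\sigma$-perimeter in $\R^3$ therefore have
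smooth boundary in the interior, for every $\sigma\in(0,1)$. By \cite{FV},
entire $\sigma$-minimal graphs in $\R^4$ are hyperplanes.

The assumptions on $f$ in Theorem \ref{SYM} enter only through Lemma \ref{RAD},
to make the blow-down homogeneous and nontrivial. What remains open for $n=3$
and $\alpha\in(0,1)$ is thus the case in which $\alpha\ge2/5$ and there is a
point $t$ with $f(t)=f'(t)=0$ that is not a local minimum of $W$. We have no
counterexample in that case.

The restriction $\alpha>0$ is more serious. The proofs of \eqref{dens} and
\eqref{pot} use $\sigma<1$, and our method gives no information for $\alpha<0$.

\end{document}
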